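# Every estimator is matched by a posterior: optimal contraction and Bernstein–von Mises priors in arbitrary dominated models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Posterior distributions can be inconsistent or biased in problems where good estimators exist. We show that in a dominated model this can always be repaired by the choice of prior. Given any procedure, there is a proper prior whose posterior expected loss is bounded in $L^p$, at every parameter value, by $p/(p-1)$ times the risk of the procedure plus an arbitrarily small constant. No compactness, entropy or prior mass condition is needed. Hence minimax and adaptive rates for any metric loss are posterior contraction rates. We also show that whenever an efficient estimator exists, some sequence of priors satisfies the semiparametric Bernstein–von Mises theorem in total variation. We give versions for a single prior that does not depend on the sample size, including a sharp $\log\log n$ penalty for rates. The results answer questions of Finocchio and Schmidt-Hieber; Hoffmann, Rousseau and Schmidt-Hieber; Castillo and Rousseau; and Ray and van der Vaart.

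## 1. Introduction

Finocchio and Schmidt-Hieber [7] prove that in the Neyman–Scott problem every i.i.d. prior on the means gives an inconsistent posterior for the variance, while a particular hierarchical prior succeeds. They point out that it is generally unclear whether posterior bias "is due to the specific choice of prior or whether this is a fundamental limitation of the Bayesian method". The same question has been asked in more specific forms.

- Hoffmann, Rousseau and Schmidt-Hieber [11, Question (I)] ask for a generic prior attaining minimax and adaptive contraction rates, given an experiment and a loss.
- Castillo and Rousseau [3, §3] obtain a Bernstein–von Mises (BvM) theorem for $\int f^2$ in white noise for smoothness above $1/4$, but with a bias term. They leave open whether any prior avoids the bias.
- Ray and van der Vaart [16, §1] ask whether a Bayesian method can match higher-order estimators of a mean response under minimal smoothness.

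### Previous results

Doob's theorem [4] gives consistency outside a prior null set. Ritov, Bickel, Gamst and Kleijn [17] show that a uniformly $\sqrt n$-consistent estimator forces $\sqrt n$-consistency of the posterior, again outside a prior null set. They also observe that combining loss functions gives, in principle, priors with both global and local minimax rates.

General results valid at every parameter use prior mass and testing conditions [8], or a contiguity condition on the prior [12]. Going beyond intrinsic losses such as Hellinger distance is described as a major open challenge in [14, §6.4]. The generic construction in [11] needs a special partition of a sieve and likelihood ratio bounds, which are verified there for white noise and density estimation.

Semiparametric BvM theorems [1, 3, 16, 20] need approximate invariance of the prior in a least favourable direction, or a differential version of it. This is checked case by case. When it fails, a common remedy is to correct the functional or the posterior afterwards [3, 20, 23].

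Existence theorems for priors are known for two other purposes. Fixed points give priors with matching coverage on finite or compact parameter spaces [5, 15]. Countable mixtures attain minimax asymptotic performance in sequential prediction [21].

### New results

1. **Theorem 1** is a finite-sample inequality transferring any risk bound to a posterior, at every parameter value.
2. **Theorem 2** shows that every estimation rate, adaptive or not, is a posterior contraction rate.
3. **Theorem 3** treats a single prior for all sample sizes. The cost is at most replacing $n$ by $n/\log n$. In totally bounded models it is $n/\log\log n$, and this is sharp.
4. **Theorem 4** shows that an efficient estimator implies the existence of priors with the BvM property.
5. **Theorem 5** gives a single such prior when efficiency holds with a logarithmic remainder along least favourable submodels.

Section 6 applies these results to the problems of [3], [16] and [7].

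### Conventions

Every model $(P_\theta)_{\theta\in\Theta}$ is dominated, with densities $p_\theta$. A prior is a probability measure on $\Theta$ that does not depend on the data. Its posterior is $\Pi(d\vartheta\mid x)\propto p_\vartheta(x)\Pi(d\vartheta)$, and $P_\Pi=\int P_\vartheta\,\Pi(d\vartheta)$. The priors we construct satisfy $P_\theta\ll P_\Pi$ at each $\theta$ for which a claim is made.

For countably supported priors, $\Theta$ may be any set. Where general priors occur, $\Theta$ is a measurable space and functions of $(\theta,x)$ are assumed jointly measurable.

## 2. The transfer inequality

Let $I$ be countable. For each $i\in I$, let $(P_{\theta,i})_{\theta\in\Theta}$ be a model dominated by a $\sigma$-finite measure $\lambda_i$. Let $L_i(\theta,x)\in[0,\infty)$ be measurable in $x$. For a prior $\Pi$, write

$$\rho_i(x)=\int L_i(\vartheta,x)\,\Pi(d\vartheta\mid x)$$

for the posterior expected loss in the $i$th model. In applications, $I$ is a single point or the set of sample sizes.

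**Theorem 1.** *Let $1<p<\infty$ and suppose that*

$$R(\theta):=\Big(\sum_i E_{\theta,i}\,L_i(\theta,X)^p\Big)^{1/p}<\infty\qquad\text{for all }\theta.$$

*For every $\delta>0$ there is a countably supported prior such that*

$$\Big(\sum_i E_{\theta,i}\,\rho_i(X)^p\Big)^{1/p}\le\frac p{p-1}R(\theta)+\delta\qquad\text{for every }\theta\in\Theta.\tag{1}$$

On average over the prior, such a bound is Jensen's inequality. To obtain it at every $\theta$, we nearly minimize that average over *unnormalized* priors. Inequality (1) follows from the first-order condition.

We use Ekeland's principle [6]. Let $G$ be a lower semicontinuous function from a complete metric space to $[0,\infty]$, with $G(\nu_0)<\infty$, and let $\eta>0$. Then there is a point $\nu$ with

$$G(\nu)+\eta\,d(\nu,\nu_0)\le G(\nu_0),\qquad G(\nu')\ge G(\nu)-\eta\,d(\nu,\nu')\quad\text{for all }\nu'.\tag{2}$$

**Proof of Theorem 1.** A dominated family has a countable subfamily with the same null sets [10]. Choose one for each $i$. Put positive masses $\nu_0(\theta)$ on the union of their index sets, small enough that $\sum_\theta\nu_0(\theta)(1+R(\theta)^p)<\infty$. The set $\mathcal K=\{\nu\in\ell^1(\Theta):\nu\ge\nu_0\}$ is complete. For $\nu\in\mathcal K$ define

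$$m_i^\nu(x)=\sum_\theta\nu(\theta)p_{\theta,i}(x),\qquad b_i^\nu(x)=\sum_\theta\nu(\theta)L_i(\theta,x)p_{\theta,i}(x).$$

By the choice of $\nu_0$, we have $m_i^\nu>0$ almost surely under every $P_{\theta,i}$. For the prior $\nu/\|\nu\|_1$, we have $\rho_i=b_i^\nu/m_i^\nu$.

Let $\varphi(b,m)=b^p/m^{p-1}$, with $\varphi(0,0)=0$, and put

$$G(\nu)=\sum_i\int\varphi(b_i^\nu,m_i^\nu)\,d\lambda_i .$$

Jensen's inequality gives $G(\nu)\le\sum_\theta\nu(\theta)R(\theta)^p$. In particular $G(\nu_0)<\infty$.

To see that $G$ is lower semicontinuous, let $\nu_k\to\nu$. Pass to a subsequence that realizes $\liminf G(\nu_k)$ and satisfies $\sum_k\|\nu_k-\nu\|_1<\infty$. Then $m_i^{\nu_k}\to m_i^\nu$ almost everywhere. Fatou's lemma for sums gives $\liminf b_i^{\nu_k}\ge b_i^\nu$. A second use of Fatou's lemma gives $\liminf G(\nu_k)\ge G(\nu)$.

Take $\nu$ from (2) with $\eta=(p-1)\delta^p$, and let $\Pi=\nu/\|\nu\|_1$. Fix $\theta$ and abbreviate $q_i=p_{\theta,i}$ and $L_i=L_i(\theta,\cdot)$. The function $\varphi$ is convex and positively homogeneous, hence subadditive. Therefore, for $t>0$,

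$$H_{i,t}:=q_iL_i^p-\frac{\varphi(b_i^\nu+tq_iL_i,\;m_i^\nu+tq_i)-\varphi(b_i^\nu,m_i^\nu)}{t}\ \ge 0 .$$

Apply (2) with $\nu'$ obtained from $\nu$ by adding mass $t$ at $\theta$. This gives $\sum_i\int H_{i,t}\,d\lambda_i\le R(\theta)^p+\eta$. Letting $t\downarrow0$ and using Fatou's lemma,

$$\sum_iE_{\theta,i}\big[L_i^p-pL_i\rho_i^{p-1}+(p-1)\rho_i^p\big]\le R(\theta)^p+\eta.\tag{3}$$

Let $U$ be the left side of (1). Young's inequality gives $pL\rho^{p-1}\le\frac{p-1}2\rho^p+C_pL^p$, so (3) implies $U<\infty$. By (3) and Hölder's inequality,

$$(p-1)U^p-pR(\theta)U^{p-1}\le\eta,\qquad\text{that is,}\qquad U^{p-1}\Big(U-\frac p{p-1}R(\theta)\Big)\le\delta^p .$$

This is impossible if $U>\frac p{p-1}R(\theta)+\delta$. ∎

**Remark (repairing a given prior).** Let $\pi_0$ be a prior with $\int R^p\,d\pi_0<\infty$. The proof is unchanged if $\pi_0$ is added to $\nu$ in the definitions of $m_i^\nu$ and $b_i^\nu$. Since $\nu_0$ may be scaled down, the first inequality in (2) shows that (1) holds for a prior proportional to $\pi_0+\nu$ with

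$$\|\nu\|_1\le\delta+\frac{\int R^p\,d\pi_0}{(p-1)\delta^p}.$$

Thus, if $\sup_\theta R(\theta)\to0$ along a sequence of problems, any priors can be changed by $o(1)$ in total variation so that the left side of (1) tends to zero uniformly in $\theta$.

## 3. Contraction rates

Let $\psi$ map $\Theta$ to a space with a pseudo-metric $\ell$. An estimator $T$ takes values in that space, with $\ell(T,\psi(\theta))$ measurable for each $\theta$. Write $\ell_\theta(\vartheta)=\ell(\psi(\vartheta),\psi(\theta))$.

**Theorem 2.** *Let $T$ be any estimator in any dominated model. Let $p>1$, $\delta>0$ and $c_p=(2p-1)/(p-1)$.*

*(a) If $r(\theta)=\|\ell(T,\psi(\theta))\|_{L^p(P_\theta)}$ is finite for all $\theta$, there is a prior with*

$$\Big\|\int\ell_\theta\,d\Pi(\cdot\mid X)\Big\|_{L^p(P_\theta)}\le c_p\,r(\theta)+\delta\qquad\text{for all }\theta .$$

*(b) For each $\varepsilon>0$ there is a prior with*

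$$E_\theta\,\Pi(\ell_\theta>2\varepsilon\mid X)\le c_p\,P_\theta\big(\ell(T,\psi(\theta))>\varepsilon\big)^{1/p}+\delta\qquad\text{for all }\theta .$$

**Proof.** For (a), take $L(\theta,x)=\ell(T(x),\psi(\theta))$. For (b), take the indicator that this quantity exceeds $\varepsilon$. In both cases the triangle inequality bounds the posterior quantity by $\rho(X)+L(\theta,X)$. Apply (1). ∎

Conversely, a posterior draw is a randomized estimator with error probability $E_\theta\Pi(\ell_\theta>\varepsilon\mid X)$. Theorem 2 covers randomized estimators, because adjoining an independent uniform variable does not change the posterior. So *the minimax contraction rate equals the minimax estimation rate in every dominated model*.

Part (a) is pointwise in $\theta$, so it preserves adaptation. Suppose $r_n(\theta)\le C_\beta\varepsilon_n(\beta)$ on each class $\Theta_\beta$, and choose $\delta_n>0$ with $\delta_n=O(\varepsilon_n(\beta))$ for every $\beta$. Markov's inequality gives one sequence of priors with

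$$\sup_{\theta\in\Theta_\beta}E_\theta\,\Pi_n\big(\ell_\theta>M_n\varepsilon_n(\beta)\mid X\big)\to0\qquad\text{for all }\beta\text{ and all }M_n\to\infty .$$

This answers the existence questions of [11], with adaptive contraction understood in the usual $M_n\to\infty$ sense.

### One prior for all sample sizes

Now let $X^n=(X_1,\dots,X_n)$ be i.i.d. from $P_\theta$. Suppose that for some nonincreasing sequence $\varepsilon_n>0$,

$$P_\theta\big(\ell(T_n,\psi(\theta))>\varepsilon_n\big)\le1/4\qquad\text{for all }\theta\text{ and all }n\ge n_0(\theta).\tag{4}$$

Call (4) *uniform* if $n_0$ does not depend on $\theta$.

**Theorem 3.** *(a) Under (4), there is a single prior such that, with $n'=\lfloor n/(200\log n)\rfloor$,*

$$\Pi(\ell_\theta>2\varepsilon_{n'}\mid X^n)\to0\qquad P_\theta\text{-almost surely, for every }\theta.$$

*If (4) is uniform, then also*

$$\sup_\theta E_\theta\,\Pi(\ell_\theta>2\varepsilon_{n'}\mid X^n)\to0.\tag{5}$$

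*(b) If (4) is uniform and the model is totally bounded in total variation, there is a single prior satisfying (5) with $n'=\lfloor n/(200\log\log n)\rfloor$.*

*(c) The order in (b) is sharp. In the model $N(\theta,1)$, $\theta\in\mathbb Q\cap[-1,1]$, condition (4) holds uniformly with $\varepsilon_n=2/\sqrt n$. Yet every prior satisfies*

$$\limsup_n\,\sup_\theta E_\theta\,\Pi\Big(|\vartheta-\theta|>\tfrac17\sqrt{\log\log n/n}\;\Big|\;X^n\Big)=1 .$$

Taking the discrete metric and $\varepsilon_n=1/3$ in (a) gives a result on testing. Partition a dominated model into countably many hypotheses. If any procedure selects the true hypothesis consistently, then under some prior its posterior probability tends to one almost surely at *every* $\theta$. There is no exceptional null set as in Doob's theorem.

**Proof.** We use the standard majority-of-blocks device. Split a sample into $k$ blocks of size $m$, discarding leftovers, and compute $T_m^{(j)}$ on block $j$. Let

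$$C=\{\vartheta:\ \ell(T_m^{(j)},\psi(\vartheta))\le\varepsilon_m\text{ for more than }k/2\text{ blocks}\}.$$

Two majorities intersect, so $\psi(C)$ has diameter at most $2\varepsilon_m$. If $m\ge n_0(\theta)$, Hoeffding's inequality gives $P_\theta(\theta\notin C)\le e^{-k/8}$. For any prior,

$$\Pi(\ell_\theta>2\varepsilon_m\mid X^n)\le\mathbf 1\{\theta\notin C\}+\Pi(C^c\mid X^n).\tag{6}$$

(a) Form $C_n$ from $X^n$ with $\lceil24\log n\rceil$ blocks. Put $C_n=\Theta$ if $n$ is too small for this. For each $\theta$, eventually $P_\theta(\theta\notin C_n)\le n^{-3}$. Apply Theorem 1 with $p=2$ and $L_n=\sqrt n\,\mathbf 1\{\theta\notin C_n\}$. It gives

$$\sum_n n\,E_\theta\,\Pi(C_n^c\mid X^n)^2<\infty,$$

with a bound independent of $\theta$ if (4) is uniform. Both claims follow from (6) and the Borel–Cantelli lemma.

(b) We use a fixed point, an idea used for coverage in [15]. For $j\ge j_0$, with $j_0$ large, form $C_j$ from the first $2^j$ observations with $\lceil80\log j\rceil$ blocks. Then $\sup_\theta P_\theta(\theta\notin C_j)\le j^{-10}$.

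Let $S_j\subset\Theta$ be a finite $1/j$-net for the total variation distance between the laws of $2^{j+1}$ observations. By [10], choose a countably supported prior $\Pi_0$ whose marginals dominate the model at every sample size. Fix weights $w_j\propto j^{-2}$ with sum $1/2$. For probability measures $\Pi_j$ on $S_j$, put

$$\Pi=\tfrac12\Pi_0+\sum_{j\ge j_0}w_j\Pi_j,\qquad g_j(\theta,\Pi)=E_\theta\max_{2^j\le n\le2^{j+1}}\Pi(C_j^c\mid X^n).$$

The sequences $(\Pi_j)$ form a compact convex product of simplices. Convergence in this product implies $\ell^1$-convergence of $\Pi$, and hence $L^1$-convergence of the numerators and denominators in Bayes' formula. The denominators are $P_\theta$-almost surely positive, so each $g_j(\theta,\cdot)$ is continuous.

Consider the correspondence that replaces each $\Pi_j$ by the probability measures on $\arg\max_{S_j}g_j(\cdot,\Pi)$. It has a closed graph and nonempty convex values, so it has a fixed point by the Kakutani–Fan–Glicksberg theorem [9].

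Under the Bayesian joint law, $\Pi(C_j^c\mid X^n)$ is a martingale for $n\ge2^j$. At the fixed point, Doob's $L^2$ inequality gives

$$w_j\max_{S_j}g_j(\cdot,\Pi)\le\int g_j(\theta,\Pi)\,\Pi(d\theta)\le2j^{-5}.$$

Hence $\sup_\Theta g_j(\cdot,\Pi)\le O(j^{-3})+1/j$. Now apply (6).

(c) Any prior has an atom $\theta_0$, of mass $w>0$ say. By symmetry assume $\theta_0\le0$. Put $n_k=100^k$ and $u_k=\frac13\sqrt{\log k/n_k}$. The intervals $J_k=\theta_0+[u_k,3u_k]$ are disjoint for large $k$. Therefore $\Pi(J_k)\le1/k$ for infinitely many $k$.

For these $k$, choose a rational $\theta_k$ within $u_k/2$ of $\theta_0+2u_k$. With $P_{\theta_k}$-probability tending to one, $|\bar X_{n_k}-\theta_0|\le3u_k$. On this event every likelihood ratio against $\theta_0$ is at most $\exp(9n_ku_k^2/2)=\sqrt k$. Thus $\Pi(J_k\mid X^{n_k})\le1/(w\sqrt k)$. Finally, $J_k$ contains the ball of radius $u_k/2$ about $\theta_k$, and $\log\log n_k\sim\log k$. ∎

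## 4. Efficiency implies a Bernstein–von Mises theorem

Let $(P_\theta^n)$ be any sequence of dominated models, not necessarily i.i.d., and let $\psi:\Theta\to\mathbb R^d$ be measurable. Let $T_n$ be an estimator and $V_n$ a statistic with values in the positive definite matrices.

**Definition.** The pair $(T_n,V_n)$ is *efficient along* $(\theta_n)$ if there are a positive definite matrix $V$, radii $r_n\to\infty$, and measurable maps $h\mapsto\theta_{n,h}\in\Theta$ on $\{|h|\le r_n\}$ with the following properties under $P^n_{\theta_n}$. Here $Z_n=\sqrt n(T_n-\psi(\theta_n))$.

- **(E1)** $\psi(\theta_{n,h})=\psi(\theta_n)+h/\sqrt n$.
- **(E2)** $Z_n\Rightarrow N(0,V)$, and $V_n\to V$ in probability.
- **(E3)** For each $h$, $\ \log(p^n_{\theta_{n,h}}/p^n_{\theta_n})=h^\top V^{-1}Z_n-\frac12h^\top V^{-1}h+o_P(1)$.

This is the usual notion of efficiency. For i.i.d. data and fixed $\theta$, suppose $T_n$ has the efficient influence function. Then (E1) and (E3) express local asymptotic normality of a least favourable submodel parametrized by $\psi$ [22, Theorem 7.2 and Chapter 25]. The submodel may change with $n$, which allows approximately least favourable directions. Letting $\theta_n$ vary gives uniform conclusions wherever efficiency is uniform.

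For a prior $\kappa$, write

$$D_n(\kappa)=\big\|\kappa(\psi\in\cdot\mid X)-N(T_n,V_n/n)\big\|_{TV}\in[0,1].$$

Set $D_n(\kappa)=1$ where the posterior is undefined.

**Theorem 4.** *There are priors $\Pi_n$ such that $D_n(\Pi_n)\to0$ in $P^n_{\theta_n}$-probability along every sequence $(\theta_n)$ along which $(T_n,V_n)$ is efficient.*

In particular, equal-tailed credible intervals have asymptotically exact coverage and efficient length. Conversely, if a posterior has the BvM property, its coordinatewise median is an efficient estimator. So the existence of an efficient estimator is also necessary.

**Proof.** *Step 1: one prior competes with all priors.* Apply Theorem 1 to the model $(P^n_\kappa)$ indexed by all priors $\kappa$ on $\Theta$. Use the loss $D_n(\kappa)$, the exponent $p=d+1$, and $\delta=1/n$. We obtain weights $\nu(\kappa)$ on countably many priors, and we set $\Pi_n=\sum_\kappa\nu(\kappa)\kappa$.

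The posterior of $\Pi_n$ is the mixture $\sum_\kappa\nu(\kappa\mid X)\,\kappa(\cdot\mid X)$. By convexity of total variation, $D_n(\Pi_n)\le\rho(X)$. Hence

$$\|D_n(\Pi_n)\|_{L^p(P^n_\kappa)}\le2\,\|D_n(\kappa)\|_{L^p(P^n_\kappa)}+1/n\qquad\text{for every prior }\kappa.\tag{7}$$

Now fix a sequence $(\theta_n)$ as in the definition. The constants $c,C$ below depend only on $V$ and $d$.

*Step 2: the Gaussian limit.* Fix $M\ge1$ and put $\gamma=N(0,M^2I)$. Let

$$g(h,z)=\exp\big(h^\top V^{-1}z-\tfrac12h^\top V^{-1}h\big),\qquad\bar g(z)=\int g(h,z)\,\gamma(dh).$$

The function $\bar g$ is the density of $N(0,V+M^2I)$ with respect to $N(0,V)$. Therefore

$$\bar g(z)\ge\det(I+M^2V^{-1})^{-1/2}\ge cM^{-d}.\tag{8}$$

The law $g(h,z)\gamma(dh)/\bar g(z)$ is $N(Az,AV)$, where $A=(I+V/M^2)^{-1}$. By Pinsker's inequality, its total variation distance $D(z)$ from $N(z,V)$ is at most $C(1+|z|)/M^2$. Thus, for $Z\sim N(0,V)$,

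$$E\,\bar g(Z)=1,\qquad E\,\bar g(Z)D(Z)^p\le CM^{-p}.\tag{9}$$

*Step 3: a local comparison prior.* Let $\kappa_n$ be the law of $\theta_{n,H}$, where $H\sim\gamma$ is conditioned on $|H|\le r_n$. Let $\Lambda_n(h)=p^n_{\theta_{n,h}}/p^n_{\theta_n}$ on this ball, and let $\Lambda_n(h)=0$ outside it. Put $\bar\Lambda_n=\int\Lambda_n\,d\gamma$. For every statistic $F\ge0$,

$$E_{\kappa_n}F\ge E_{\theta_n}\bar\Lambda_nF.\tag{10}$$

For fixed $h$, the variables $\Lambda_n(h)\ge0$ have mean at most one and converge in law to a variable of mean one. They are therefore uniformly integrable. By (E3), for every $K$,

$$E_{\theta_n}\,|\Lambda_n(h)-g(h,Z_n)|\,\mathbf 1\{|Z_n|\le K\}\to0 .$$

These expectations are bounded uniformly in $h$ and $n$. Dominated convergence and tightness of $Z_n$ give $\int|\Lambda_n(h)-g(h,Z_n)|\,\gamma(dh)=o_P(1)$. Together with (8), (E1) and (E2), this yields

$$\bar\Lambda_n=\bar g(Z_n)+o_P(1),\qquad D_n(\kappa_n)=D(Z_n)+o_P(1).$$

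Apply (10) with $F=1-D_n(\kappa_n)^p$. Fatou's lemma for convergence in law and (9) give

$$\limsup_nE_{\kappa_n}D_n(\kappa_n)^p\le CM^{-p}.$$

By (7), the same bound holds for $E_{\kappa_n}D_n(\Pi_n)^p$, with a larger $C$.

*Step 4: return to $\theta_n$.* By (8), $P_{\theta_n}(\bar\Lambda_n<cM^{-d}/2)\to0$. So (10) and Markov's inequality give, for each $\varepsilon>0$,

$$\limsup_nP_{\theta_n}\big(D_n(\Pi_n)>\varepsilon\big)\le C\varepsilon^{-p}M^{d-p}=C\varepsilon^{-p}/M .$$

The priors $\Pi_n$ do not depend on $M$. Let $M\to\infty$. ∎

## 5. A single Bernstein–von Mises prior

Let the data be i.i.d. We now use submodels that are least favourable at each of their points, the "universal" least favourable submodels of van der Laan and Gruber [13].

**Definition.** A point $\theta$ is *regular* for $(T_n)$ if there are an open ball $B\subset\mathbb R^d$ centred at $t_0=\psi(\theta)$ and a measurable map $t\mapsto\theta_t$ from $B$ to $\Theta$ such that $\theta_{t_0}=\theta$, $\psi(\theta_t)=t$, and the following hold.

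- **(R1)** The densities $p_{\theta_t}$ have a common positivity set. On it, $l_t=\log p_{\theta_t}$ is $C^3$ in $t$, and its derivatives of orders one to three are bounded by a function $F(x)$ with $\sup_tE_{\theta_t}e^{cF}<\infty$ for some $c>0$. The Fisher information $I_t$ has eigenvalues bounded away from zero.
- **(R2)** With $\Delta_n(t)=I_t^{-1}n^{-1/2}\sum_{i\le n}\dot l_t(X_i)$,
$$\sup_{t\in B}E_{\theta_t}\big[1\wedge|\sqrt n(T_n-t)-\Delta_n(t)|\big]=O\big((\log n)^{-42}\big).$$

All constants may depend on $\theta$. The exponent 42 is not optimized, and any polynomial remainder suffices.

**Theorem 5.** *There is a single prior $\Pi$ such that, at every regular $\theta$,*

$$\big\|\Pi(\psi\in\cdot\mid X^n)-N(T_n,I_{t_0}^{-1}/n)\big\|_{TV}\to0\qquad\text{in }P_\theta\text{-probability.}$$

**Proof.** Write $s=\log n$. Say that an event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-K})$ for every $K$. Condition (R1) permits differentiation under the integral, so $E_{\theta_t}\dot l_t=0$ and $E_{\theta_t}\ddot l_t=-I_t$.

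*Step 1: an estimator with very small failure probability.* We construct statistics $\tilde T_n,\tilde V_n$, not depending on $\theta$, such that along each regular submodel, w.o.p. and uniformly in $t$,

$$\sqrt n(\tilde T_n-t)=\Delta_n(t)+O(s^{-7}),\qquad\tilde V_n=I_t^{-1}+O(s^{-7}),\qquad|\Delta_n(t)|\le s.\tag{11}$$

Use $k=\lceil s^{20}\rceil$ blocks of size $m=\lfloor n/k\rfloor$. Let $T^\circ$ be the coordinatewise median of the block estimates $T_m^{(j)}$. Put $U_j=T_m^{(j)}$ if $\sqrt m\,|T_m^{(j)}-T^\circ|\le s^2$, and $U_j=T^\circ$ otherwise. Define

$$\tilde T_n=\frac1k\sum_jU_j,\qquad\tilde V_n=\frac mk\sum_j(U_j-\tilde T_n)(U_j-\tilde T_n)^\top .$$

Replace $\tilde V_n$ by the identity if it is singular. For the finitely many $n$ where the blocks are not defined, use $(0,I)$.

Let $Y_j$ be $\Delta_m(t)$ computed on block $j$. Call the block *bad* if $|\sqrt m(T_m^{(j)}-t)-Y_j|>s^{-21}$. By (R2), a block is bad with probability $O(s^{-21})$. By independence, the probability of at least $s$ bad blocks is at most $(C/s)^s$. Bernstein's inequality gives $\max_j|Y_j|\le s$ and $|\Delta_n(t)|\le s$ w.o.p.

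On these events $\sqrt m\,|T^\circ-t|=O(s)$, so for large $n$ no good block is replaced. Put $W_j=\sqrt m(U_j-t)$. Then $W_j-Y_j$ is $O(s^{-21})$ on good blocks and $O(s^2)$ on bad blocks. Therefore

$$\sqrt{km}\,(\tilde T_n-t)=\Delta_{km}(t)+O\big(\sqrt k\,s^{-21}+s^3/\sqrt k\big)=\Delta_{km}(t)+O(s^{-7}).$$

Fewer than $k$ observations are unused, and w.o.p. each has $F\le s^2$. So $km$ may be replaced by $n$, which proves the first claim in (11).

The mean of the $W_j$ is then $O(s^{-9})$, and

$$\frac1k\sum_jW_jW_j^\top=\frac1k\sum_jY_jY_j^\top+O(s^{-15}).$$

The matrices $Y_jY_j^\top\mathbf 1\{|Y_j|\le s\}$ are independent, with entries bounded by $s^2$. Their means are $I_t^{-1}+O(1/n)$, by Cauchy–Schwarz and the bounded fourth moments of $Y_j$. By Hoeffding's inequality, their average is within $O(s^3/\sqrt k)=O(s^{-7})$ of its mean w.o.p. This proves (11).

From now on, $D_n$ is defined using $(\tilde T_n,\tilde V_n)$.

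*Step 2: a prior on each submodel.* For regular $\theta$, let $\kappa_\theta$ be the law of $\theta_\tau$, where $\tau$ has density

$$w(t)\propto\exp\{-1/\operatorname{dist}(t,\partial B)\},\qquad t\in B.$$

We claim that

$$D_n(\kappa_\theta)=O(s^{-3})\qquad\text{w.o.p. under }P^n_{\kappa_\theta}.\tag{12}$$

Work under the joint law of $(\tau,X^n)$, and let $J=\{t:\sqrt n\,|t-\tilde T_n|\le s^2\}$. By (11), $\tau\in J$ w.o.p. The expected posterior mass of $J^c$ equals $P(\tau\notin J)$. By Markov's inequality, that mass is at most $1/n$ w.o.p. The same bound holds for the mass of $J^c$ under $N(\tilde T_n,\tilde V_n/n)$.

Also, $\operatorname{dist}(\tau,\partial B)\ge s^{-2}$ w.o.p. Then $J\subset B$, and $\log w$ varies by $O(s^6/\sqrt n)$ on $J$.

For $t\in J$ put $h=\sqrt n(t-\tau)$, so that $|h|\le2s^2$. By Bernstein's inequality, w.o.p. $n^{-1}\sum_i\ddot l_\tau(X_i)=-I_\tau+O(s/\sqrt n)$ and $n^{-1}\sum_iF(X_i)=O(1)$. Taylor's formula and (11) give, uniformly on $J$,

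$$\begin{aligned}\sum_i(l_t-l_\tau)(X_i)&=h^\top I_\tau\Delta_n(\tau)-\tfrac12h^\top I_\tau h+O(s^6/\sqrt n)\\&=c(\tau,X^n)-\tfrac n2(t-\tilde T_n)^\top\tilde V_n^{-1}(t-\tilde T_n)+O(s^{-3}),\end{aligned}$$

where $c(\tau,X^n)$ does not depend on $t$. So the posterior and the normal law, both conditioned on $J$, have density ratio $1+O(s^{-3})$. This proves (12).

*Step 3: combining the priors.* Apply Theorem 1 with $p=2$ to the models $(P^n_{\kappa_\theta})$, $n\ge2$, indexed by the regular $\theta$. Use the losses

$$L_n(\theta,X^n)=n^{d/2}\,\mathbf 1\{D_n(\kappa_\theta)>1/\log n\}.$$

By (12), $R(\theta)<\infty$. Let $\Pi$ be the resulting countable mixture of the priors $\kappa_\vartheta$. Let $\beta_n$ be the posterior weight of the components with $D_n(\kappa_\vartheta)>1/\log n$. Convexity and (1) give

$$D_n(\Pi)\le\frac1{\log n}+\beta_n,\qquad\sum_nn^d\,E_{\kappa_\theta}\beta_n^2<\infty\quad\text{for every regular }\theta .$$

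Let $\Lambda_n=dP^n_{\kappa_\theta}/dP^n_\theta$. Under $P_\theta$, the log likelihood ratio is $O_P(1)$ uniformly on $|t-t_0|\le n^{-1/2}$. Hence $\Lambda_n\ge n^{-d/2}e^{-O_P(1)}$. For every $\varepsilon>0$,

$$P_\theta(\beta_n>\varepsilon)\le P_\theta(\Lambda_n<n^{-d})+n^d\varepsilon^{-2}E_{\kappa_\theta}\beta_n^2\to0 .$$

Finally, (11) and (R2) allow us to replace $(\tilde T_n,\tilde V_n)$ by $(T_n,I_{t_0}^{-1})$. ∎

## 6. Applications

### Quadratic functionals

**Corollary 6.** *Let $\psi(f)=\int_0^1f^2$. In each model below, a single prior, depending neither on $n$ nor on the smoothness, satisfies the BvM theorem in total variation with efficient centring and no bias term.*

*(a) In the white noise model $dY=f\,dx+n^{-1/2}dW$, this holds at every nonzero $f$ of Sobolev smoothness $\beta>1/4$.*

*(b) For an i.i.d. sample from a continuous density on $[0,1]$, it holds at every nonuniform $f$ of Hölder smoothness $\beta>1/4$.*

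Part (a) answers the question of Castillo and Rousseau. At the excluded functions the efficient variance is zero. Below smoothness $1/4$ the minimax rate is slower than $n^{-1/2}$ (see [2] and [3, §3]).

**Proof.** Let $K=\lceil n/(\log n)^{84}\rceil$.

(a) By sufficiency, the model is that of $n$ i.i.d. observations with unit noise. Take the path $f_u=uf$ for $u$ near 1, parametrized by $t=u^2\|f\|_2^2$. Then (R1) holds, and $\Delta_n(t)=2\int f_u\,dW$.

Let $Y_j$ be the observed coefficients in the basis defining the Sobolev classes, and put $T_n=\sum_{j\le K}(Y_j^2-1/n)$. With $\xi_j$ the standard normal noise coefficients, the remainder in (R2) is

$$-\sqrt n\sum_{j>K}f_{u,j}^2-2\sum_{j>K}f_{u,j}\xi_j+n^{-1/2}\sum_{j\le K}(\xi_j^2-1).$$

Uniformly in $u$, its expected absolute value is

$$O\big(\sqrt n\,K^{-2\beta}+K^{-\beta}+\sqrt{K/n}\big)=O\big((\log n)^{-42}\big).\tag{13}$$

(b) We may assume $\beta\le1$. For small $|u|$, put $f_u=f/\{c_u(1-uf)\}$, where $c_u$ is the normalizing constant. These densities are uniformly $\beta$-Hölder, and $\log f_u$ has bounded $u$-derivatives of orders one to three on $\{f>0\}$. With $v_u=\operatorname{Var}_{f_u}f_u(X)$,

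$$\partial_u\log f_u=c_u\big(f_u-\psi(f_u)\big),\qquad\partial_u\psi(f_u)=2c_uv_u .$$

Since $f$ is continuous and nonuniform, $v_0>0$. So we may parametrize by $t=\psi(f_u)$. Then (R1) holds, and $I_t^{-1}\dot l_t=2(f_u-t)$.

Divide $[0,1]$ into $K$ equal bins. Let $T_n$ be the U-statistic with kernel $K\,\mathbf 1\{x,y\text{ lie in the same bin}\}$, and let $\bar f_u$ be the binwise average of $f_u$. Hoeffding's decomposition is

$$T_n-t=-\|f_u-\bar f_u\|_2^2+\frac2n\sum_i\big(\bar f_u(X_i)-E\bar f_u(X)\big)+Q_n,\qquad EQ_n^2\le\frac{2K\|f_u\|_\infty}{n(n-1)}.$$

Since $\|f_u-\bar f_u\|_\infty=O(K^{-\beta})$, the bound (13) holds again.

In both cases Theorem 5 applies. ∎

### Missing data

We observe i.i.d. copies of $(W,R,RY)$. Here $W\in[0,1]^D$ has density $f$, and the binary variables $R,Y$ are independent given $W$. Write $1/a=P(R=1\mid W)$ and $b=P(Y=1\mid W)$. Let $\Theta$ consist of all triples $(a,b,f)$ with $1/a$ and $b$ bounded away from 0 and 1, and $f$ bounded away from 0 and $\infty$. The target is $\psi=\int bf$.

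**Corollary 7.** *Fix $\alpha,\beta,\gamma>0$ with $\alpha+\beta>D/2$. There are priors $\Pi_n$ on $\Theta$ that satisfy the BvM theorem in total variation whenever $a\in C^\alpha$, $b\in C^\beta$ and $f\in C^\gamma$.*

This answers the question of Ray and van der Vaart in the root-$n$ regime. For $\alpha+\beta<D/2$ the root-$n$ rate is unattainable (see [16, §2]), and Theorem 2 transfers the slower optimal rates.

**Proof.** Under these conditions, Robins et al. [18] construct an estimator $T_n$ that is asymptotically linear with the efficient influence function

$$\chi=Ra(W)(Y-b(W))+b(W)-\psi .$$

Let $V=E\chi^2>0$. To estimate $V$, split the sample into $m=\lfloor\sqrt n\rfloor$ blocks of size $m$. The empirical interquartile range of the values $\sqrt m\,T_m^{(j)}$ converges in probability to that of $N(0,V)$. This gives (E2).

Keep $a$ fixed and set $\operatorname{logit}b_u=\operatorname{logit}b+ua$ and $f_u\propto fe^{ub}$. This smooth path has score $\chi$ at $u=0$, and $d\psi/du=V$ there. Parametrizing it by $\psi$ gives (E1), and local asymptotic normality gives (E3). Apply Theorem 4. ∎

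In the Robins–Ritov problem [19], $a$ and $f$ are known and $b$ is merely measurable. Fit a universally $L^2$-consistent regression estimator $\hat b$ on one half of the sample. On the other half, average $\int\hat bf+Ra(Y-\hat b)$. Then exchange the halves and average the two results.

Given $\hat b$, each half-sample estimate differs from $\psi$ plus the average of $Ra(Y-b)$ by a centred term of variance $O(\|\hat b-b\|_2^2/n)$. The same proof, with $f$ held fixed along the path, therefore gives priors with the BvM property at *every* such $b$. These priors depend on the known propensity score, as the argument of [19] leads one to expect.

### The Neyman–Scott problem

In the model of [7], a fixed positive fraction of the observations, denoted $Y$, have known mean zero. The estimator $\log\overline{Y^2}$ of $\log\sigma^2$ has $L^2$-risk $O(n^{-1/2})$, uniformly in all parameters. Theorem 2 gives proper priors $\Pi_n$ whose posteriors for $\log\sigma^2$ contract at rate $n^{-1/2}$, uniformly over all variances and all mean vectors. By the remark in Section 2, each inconsistent i.i.d. prior of [7] becomes uniformly consistent after a change of $o(1)$ in total variation.

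## 7. Scope

These are existence theorems. The priors depend on the target and on a reference estimator, and we make no claim that they can be computed efficiently. The adaptive rates of Theorem 2 and the unrestricted result of Theorem 4 use priors that depend on $n$. Theorem 3(c) shows that such dependence cannot always be removed without loss. We have not determined whether, in every dominated model, a consistent estimator with no rate at all yields a single prior that is consistent everywhere.

## References

1. P. J. Bickel and B. J. K. Kleijn. The semiparametric Bernstein–von Mises theorem. *Ann. Statist.* 40 (2012).
2. P. J. Bickel and Y. Ritov. Estimating integrated squared density derivatives: sharp best order of convergence estimates. *Sankhyā A* 50 (1988).
3. I. Castillo and J. Rousseau. A Bernstein–von Mises theorem for smooth functionals in semiparametric models. *Ann. Statist.* 43 (2015).
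4. J. L. Doob. Application of the theory of martingales. *Colloques Internationaux du CNRS* 13 (1949).
5. H. Duanmu, D. M. Roy and A. Smith. Existence of matching priors on compact spaces. arXiv:2011.03655.
6. I. Ekeland. On the variational principle. *J. Math. Anal. Appl.* 47 (1974).
7. G. Finocchio and J. Schmidt-Hieber. Bayesian variance estimation in the Gaussian sequence model with partial information on the means. arXiv:1904.04525.
8. S. Ghosal, J. K. Ghosh and A. W. van der Vaart. Convergence rates of posterior distributions. *Ann. Statist.* 28 (2000).
9. I. L. Glicksberg. A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points. *Proc. Amer. Math. Soc.* 3 (1952).
10. P. R. Halmos and L. J. Savage. Application of the Radon–Nikodym theorem to the theory of sufficient statistics. *Ann. Math. Statist.* 20 (1949).
11. M. Hoffmann, J. Rousseau and J. Schmidt-Hieber. On adaptive posterior concentration rates. *Ann. Statist.* 43 (2015).
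12. B. J. K. Kleijn. Frequentist validity of Bayesian limits. *Ann. Statist.* 49 (2021).
13. M. van der Laan and S. Gruber. One-step targeted minimum loss-based estimation based on universal least favorable one-dimensional submodels. *Int. J. Biostat.* 12 (2016).
14. A. Maleki et al. High-dimensional statistics: reflections on progress and open problems. arXiv:2605.05076.
15. U. K. Müller and A. Norets. Coverage inducing priors in nonstandard inference problems. *J. Amer. Statist. Assoc.* 111 (2016).
16. K. Ray and A. W. van der Vaart. Semiparametric Bayesian causal inference. *Ann. Statist.* 48 (2020).
17. Y. Ritov, P. J. Bickel, A. C. Gamst and B. J. K. Kleijn. The Bayesian analysis of complex, high-dimensional models: can it be CODA? *Statist. Sci.* 29 (2014).
18. J. M. Robins, L. Li, R. Mukherjee, E. Tchetgen Tchetgen and A. W. van der Vaart. Minimax estimation of a functional on a structured high-dimensional model. *Ann. Statist.* 45 (2017).
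19. J. M. Robins and Y. Ritov. Toward a curse of dimensionality appropriate (CODA) asymptotic theory for semi-parametric models. *Stat. Med.* 16 (1997).
20. P. Rosa. Semiparametric Bernstein–von Mises theorems from Stein's method. arXiv:2609.37939.
21. D. Ryabko. Universality of Bayesian mixture predictors. arXiv:1610.08249.
22. A. W. van der Vaart. *Asymptotic Statistics.* Cambridge University Press, 1998.
23. A. Yiu, E. Fong, C. Holmes and J. Rousseau. Semiparametric posterior corrections. *J. R. Stat. Soc. B* 87 (2025).
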